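# The isomorphism problem for two-dimensional Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an Artin group is isomorphic to a given two-dimensional Artin group if and only if their defining graphs differ by diagram twists. The proof reconstructs the incidence pattern of standard trees in the Deligne complex from the abstract group. It then recovers the defining graph from the homologically indecomposable polygons of standard trees.

## 1. Introduction

Let $\Gamma$ be a finite simplicial graph whose edges $ab$ carry integer labels $m_{ab}\ge2$. The Artin group $A_\Gamma$ is generated by the vertices, with a relation $aba\cdots=bab\cdots$ for each edge, where both sides have $m_{ab}$ letters. We call $\Gamma$ *two-dimensional* if the labels of every triangle satisfy $\frac1p+\frac1q+\frac1r\le1$. This includes all triangle-free graphs and all graphs of *large type* (all labels at least 3).

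Suppose $\Gamma=\Gamma_0\cup\Gamma_1$, where $\Gamma_0\cap\Gamma_1$ is a closed edge $ab$ with odd label. A *twist* reglues $\Gamma_1$ to $\Gamma_0$ with $a$ and $b$ interchanged. Brady, McCammond, Mühlherr and Neumann [BMMN] showed that this does not change the group. The twist conjecture predicts that such moves, together with their higher-rank analogues, account for all pairs of graphs with isomorphic Artin groups.

**Theorem A.** *Let $\Gamma$ be two-dimensional and let $\Gamma'$ be any labelled graph. Then $A_\Gamma\cong A_{\Gamma'}$ if and only if a finite sequence of twists takes $\Gamma$ to a labelled graph isomorphic to $\Gamma'$.*

A twist class is finite and computable. So it is decidable whether two Artin groups are isomorphic, provided one of them is two-dimensional. It also follows that a two-dimensional Artin group determines its number of standard generators, its multiset of labels and its Coxeter group.

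**Previous results.** The isomorphism problem was solved for right-angled Artin groups by Droms [Dr], and within spherical type by Paris [Pa]. Crisp [Cr] treated connected triangle-free graphs of large type. Vaskou [V1] treated all graphs of large type, and Martin–Vaskou [MV] showed that only one of the two graphs need be assumed of large type. They record the two-dimensional case as open.

In dimension two, partial invariants were known. These include the set of labels [MV], invariants coming from dihedral subgroups [V1], and the girth and, in hyperbolic type, a weighted girth [Sa]. Jones–Mangioni–Sartori [JMS] proved a combination theorem over cut vertices for generating sets with the same reflections.

Fioravanti [Fi] recently proved the twist conjecture for Coxeter groups. That does not give Theorem A, because isomorphisms of Artin groups need not descend to the Coxeter groups, and we do not use it.

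Theorem A is new in allowing edges labelled 2, with no restriction on Euclidean triangles, right-angled squares, leaves or separating subgraphs. The proof also gives the following.

**Theorem B.** *Let $\Gamma$ be connected and of large type, with at least three vertices. Suppose it remains connected after deleting any vertex, or any two adjacent vertices. Then $\operatorname{Aut}(A_\Gamma)$ is generated by conjugations, graph automorphisms and the inversion of all generators.*

This was known for triangle-free graphs [Cr], for complete graphs [V2], for labels at least 6 [BMV], and for graphs with a twistless hierarchy terminating in twistless stars [HOV].

**Method.** We use the idea of Vaskou [V2]: describe the vertices and standard trees of the Deligne complex algebraically, and control polygons of standard trees by Gauss–Bonnet and systems of arrows. In dimension two there are two obstacles.

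* Isomorphisms need not preserve standard trees. In Sections 3 and 4 we find every way this fails and correct it by automorphisms.
* Even a triangle of standard trees need not lie in one chamber [BMV]. In Sections 5 and 6 we use only polygons that are not homological sums of lighter ones.

The graph $\Theta$ of Section 5 and the use of minimal cycles go back to Crisp [Cr]. Longer cycles of standard trees are studied in [BMV, HOV, Sa]. Our "jumps" are a version of the arrows of [V1, V2]. Proposition 3.3 overlaps with results of [MP1, MV, V1], but we prove the form we need. The tree arguments of Section 4 are in the spirit of [MT, JMS].

## 2. Preliminaries

### Artin groups

Let $A=A_\Gamma$ have standard generating set $S$. Write $C(\cdot)$ for centralisers in $A$, and $A_K$ for the subgroup generated by a set $K$. The *height* is the homomorphism $A\to\mathbb Z$ sending $S$ to 1. A *reflection* is a conjugate of an element of $S\cup S^{-1}$, and $R_S$ is the set of reflections. We use the following known facts.

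**(A1)** For $K,L\subseteq S$, the group $A_K$ is the Artin group of the subgraph spanned by $K$, and $A_K\cap A_L=A_{K\cap L}$ [vdL].

**(A2)** An *odd class* is a class of vertices joined by paths of odd edges. Two generators are conjugate if and only if they lie in the same odd class. The group $H_1(A)$ is free abelian on the odd classes.

**(A3)** For an edge $ab$ with label $m$, let $\Delta_{ab}=aba\cdots$ ($m$ letters). If $m$ is odd, conjugation by $\Delta_{ab}$ interchanges $a$ and $b$. Put $z_{ab}=\Delta_{ab}$ for even $m$ and $z_{ab}=\Delta_{ab}^2$ for odd $m$. This is a power of $ab$, central in $A_{ab}$.

For $m\ge3$ it generates the centre, and the quotient by the centre is $\mathbb Z/2*\mathbb Z/m$ ($m$ odd) or $\mathbb Z*\mathbb Z/\frac m2$ ($m$ even). So in this case $A_{ab}$ determines $m$, contains the free group $F_2$, and is not of the form $\mathbb Z\times(\text{free})$. Its non-central elements have abelian centralisers. The centraliser of $a^k$ in it is $\langle a,z_{ab}\rangle$ for $k\neq 0$ [Cr, Lemma 7].

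**(A4)** [MP1, Lemma 3.1] Let $m=m_{ab}\ge3$. If $a^{j_0}b^{j_1}\cdots b^{j_{2m-1}}=1$ with all exponents nonzero, then up to cyclic permutation the exponents are
$$(k,\underbrace{\epsilon,\dots,\epsilon}_{m-1},-k,\underbrace{-\epsilon,\dots,-\epsilon}_{m-1}),\qquad \epsilon=\pm1 .$$
For $m=2$ they are $(k,l,-k,-l)$.

By (A3), a twist is realised inside $A$ by replacing $S=S_0\cup S_1$ with the Artin generating set $S_0\cup\Delta_{ab}S_1\Delta_{ab}^{-1}$. This does not change $R_S$. In particular, the "if" part of Theorem A holds.

A *block* of a graph is a maximal connected subgraph with no cut vertex of its own.

**Lemma 2.1.** *Let $\Gamma$ be connected. For each block $B$ and each odd class $O$ meeting it, choose $o(B,O)\in B\cap O$. Take the disjoint union of the blocks and, for each $O$, identify all the vertices $o(B,O)$. The resulting graph is twist equivalent to $\Gamma$.*

*Proof.* Suppose $\Gamma$ is a wedge of $\Lambda_0$ and $\Lambda_1$ at $a$, and $ab$ is an odd edge of $\Lambda_0$. Twisting $\Lambda_1\cup ab$ slides the point of attachment to $b$.

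Fix $O$. Any two vertices of $B\cap O$ are joined by an odd path inside $B$. Order the blocks meeting $O$ as $B_1,B_2,\dots$ so that each meets the union of its predecessors in one vertex, which belongs to $O$. For $i=2,3,\dots$, slide the branch at that vertex containing $B_i$ to $o(B_1,O)$. Then slide the point of attachment within $B_i$ to $o(B_i,O)$. The gluings in other odd classes are unaffected, so we can treat each class in turn. ∎

### The Deligne complex

Now let $\Gamma$ be two-dimensional and connected, with at least one edge. For $K\subseteq S$, let $K^\perp$ be the set of vertices joined to every vertex of $K$ by an edge labelled 2. If $K\neq\emptyset$, then $K^\perp$ is *independent*, meaning that it spans no edge.

The Deligne complex $X$ realises the poset of cosets $gA_K$, where $K$ is empty, a vertex or an edge. The vertex $gA_K$ has *type* $K$ and *rank* $|K|$. A rank 2 vertex carries the label of its type. The action of $A$ preserves types.

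Let $X^*$ be the subgraph spanned by the vertices of rank 1 and 2. The type of an edge of $X^*$ is that of its rank 1 vertex. The star of a rank 0 vertex $g$ is a *chamber*. It is the cone on a subdivided copy $g\Gamma\subseteq X^*$ of $\Gamma$.

Make each triangle $(g,g\langle a\rangle,gA_{ab})$ Euclidean, with $d(g,g\langle a\rangle)=1$, a right angle at $g\langle a\rangle$, and angle $\pi/(2m_{ab})$ at $gA_{ab}$.

**(D1)** $X$ is CAT(0) [CD], and every element of $A$ is elliptic or hyperbolic. The link of a rank 0 vertex is $\Gamma$, with the edge $ab$ having length $\pi-\pi/m_{ab}$. We call this length the *weight* of the edge. The link of a rank 1 vertex is complete bipartite, with edges of length $\pi/2$.

The next two facts follow from (A3) and the convexity of fixed sets; see [Cr, Lemma 8] and [MP2, §4].

**(D2)** For a reflection $r$ and $k\ne0$, the *standard tree* $T_r=\operatorname{Fix}(r)=\operatorname{Fix}(r^k)$ is a subtree of $X^*$ that is convex in $X$. Its edges have stabiliser $\langle r\rangle$. In particular, a reflection lying in $A_{ab}$ is conjugate there to $a^{\pm1}$ or $b^{\pm1}$. Distinct standard trees meet in at most one point, which has rank 2. A nontrivial elliptic element that is not a power of a reflection fixes exactly one point, which has rank 2. This applies to the nontrivial powers of $z_{ab}$.

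**(D3)** $C(r^k)=C(r)\cong\mathbb Z\times F$, where $F=C(r)/\langle r\rangle$ is free. The group $F$ acts on $T_r$ with trivial stabilisers except at rank 2 vertices. There the stabiliser is generated by the corresponding conjugate of some $z_{ab}$.

By Bass–Serre theory, for $r=s\in S$ the rank of $F$ is at least the valence of $s$, with equality if all edges at $s$ are even. Call $s$ an *even tip* if it has valence one and its edge is even. If $|S|\ge3$ and $s$ is not an even tip, then $s$ is conjugate to a vertex of valence at least two, so $C(s)$ contains $F_2$.

### Tiles

Let $M\to X$ be either a flat plane or a reduced disc diagram with boundary in $X^*$. The triangles around a rank 0 vertex of $M$ form a *tile*, and the image $g\in A$ of that vertex is its *centre*. The boundary of a tile maps to an immersed closed path in $\Gamma$, its *type*. The weight of this path is the angle at the centre. The rank 2 vertices are the corners of the tile, and each side contains one rank 1 vertex.

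A tile of weight $2\pi$ is either a *square*, with all labels 2, or a *Euclidean triangle*, with labels $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. In both cases its type is an induced cycle.

At an interior rank 1 vertex of type $a$ and angle $2\pi$, two distinct tiles share a side. Their centres are $g$ and $ga^k$ with $k\ne0$, and we call $k$ the *jump* from the first to the second. Their types share two consecutive edges. Hence:

**(T)** If two such tiles have induced cycles as types, and one type is a triangle, then the types are equal.

### A reduction

**Lemma 2.2.** *Theorem A holds when $\Gamma$ is an edge. In general, it suffices to prove it when both graphs are two-dimensional and connected, with at least three vertices.*

*Proof.* A two-dimensional Artin group has cohomological dimension at most 2 [CD]. Every other Artin group contains a spherical Artin group of rank 3, and hence contains $\mathbb Z^3$. So $\Gamma'$ is two-dimensional.

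The Artin group of a connected graph with an edge is freely indecomposable and not cyclic. Indeed, each edge group is non-cyclic with infinite centre, and adjacent edge groups intersect nontrivially. By uniqueness of Grushko decompositions, we may assume that both graphs are connected. The cases $A\cong\mathbb Z$ and $A\cong\mathbb Z^2$ are clear.

Suppose $\Gamma$ is an edge with label at least 3, and let $z$ generate the centre. For each edge $e$ of $\Gamma'$, the element $z$ fixes the unique fixed point of $z_e$ in the Deligne complex of $\Gamma'$. If $\Gamma'$ had two edges, (D2) and (D3) would give $A=C(z)\cong\mathbb Z\times(\text{free})$, which is false. So $\Gamma'$ is an edge, and it has the same label by (A3). ∎

From now on $S$ and $S'$ are Artin generating sets of one group $A$. Their graphs $\Gamma$ and $\Gamma'$ are two-dimensional and connected, with at least three vertices.

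## 3. Elements with large centralisers

If $L$ is independent, then $A_L$ is free. The *support* of $x\in A_L$ is the set of letters in its cyclic reduction.

**Lemma 3.1.** *Let $L$ be independent with $|L|\ge2$, and let $x\in A_L$ have support $L$. Then:*

1. *$x$ is hyperbolic, and the type of every rank 2 vertex on an axis of $x$ meets $L$;*
2. *$C(x)=C_{A_L}(x)\times A_{L^\perp}$;*
3. *$C(A_L)=C([A_L,A_L])=A_{L^\perp}$.*

*Proof.* The cosets contained in $A_L\times A_{L^\perp}$ span a product of trees $X_L\times X_{L^\perp}\subseteq X$. Let $\ell$ be the axis of $x$ in $X_L$. By (D1) it is a local geodesic in $X$, so it is an axis in $X$. Every line $\ell\times\{y\}$ is translated by the same amount, so it is also an axis.

We claim that $P=\ell\times X_{L^\perp}$ is the union $\operatorname{Min}(x)$ of all axes. Otherwise some flat strip meets $P$ exactly in one boundary line $\ell\times\{y\}$. If $y$ is not a rank 0 vertex, then $P$ contains a neighbourhood in $X$ of a generic point of that line, which is a contradiction.

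So suppose $y$ has rank 0. At each rank 0 vertex of the line, the strip gives a path of length $\pi$ in $\Gamma$ between two letters of $L$. This path consists of two edges labelled 2, with some middle vertex $k$. At each rank 1 vertex of the line, the strip gives a path in the link through a single rank 2 vertex. So $k$ is the same all along the line. Thus $k\in L^\perp$ and the strip begins inside $P$, again a contradiction.

This proves (1). Since $C(x)$ preserves $P$, it lies in $A_L\times A_{L^\perp}$, which gives (2). For (3), apply (2) to an element of $[A_L,A_L]$ with support $L$. ∎

Next consider the tiling of the plane by a Euclidean triangle reflection group. Its lines are called *walls*. Let $h$ be an integer function on the tiles, and call its differences across sides *jumps*. Say that $h$ is *admissible* if, around each vertex, the jumps either all vanish or have the form in (A4), where $k$ and $l$ may now be zero.

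Opposite entries in (A4) are negatives of each other. So the jump across a wall in a given direction is constant along the wall. Declare one direction of walls horizontal. For a non-horizontal wall $M$, let $j(M)$ be its jump from left to right. Let $\rho_\ell$ denote the reflection of the plane in a wall $\ell$.

**Lemma 3.2.** *Let $h$ be admissible, and let $j$ be invariant under a nontrivial horizontal translation of the tiling. Suppose $j\circ\rho_\ell=j$ for some horizontal wall $\ell$. Then for every horizontal wall $\ell'$ with nonzero jump and every non-horizontal wall $M$,*
$$\operatorname{sgn}j(\rho_{\ell'}M)=\operatorname{sgn}j(M)\in\{-1,0,1\}.$$

*Proof.* For vertical $M$ there is nothing to prove. Let $\mathcal M$ be a parallel class of walls of negative slope, and let $\mathcal M'$ be its mirror class.

Let $M\in\mathcal M$. Passing from left to right just above the vertex $M\cap\ell'$, we cross $M$ before $\rho_{\ell'}M$. By the form in (A4), the signs of the jumps we meet are non-increasing if the upward jump across $\ell'$ is positive, and non-decreasing if it is negative. So the differences
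$$\operatorname{sgn}j(M)-\operatorname{sgn}j(\rho_{\ell'}M),\qquad M\in\mathcal M,$$
are all nonnegative or all nonpositive.

Their sum over one period is the sum of $\operatorname{sgn}j$ over a period of $\mathcal M$, minus the corresponding sum for $\mathcal M'$. This is zero by the hypothesis on $\ell$. Hence every difference is zero. ∎

A *product pair* is a pair $(K,L)$ of subsets of $S$ with $K=L^\perp$, $L=K^\perp$ and $|K|,|L|\ge2$.

For a triangle $J=\{a,b,c\}$ with $m_{ab}=m_{bc}=4$ and $m_{ac}=2$, put $\tau_J=babc$. Its conjugacy class in $A_J$ is unchanged on interchanging $a$ and $c$. There is an automorphism (compare [CC])
$$\eta\colon A_J\to A_J,\qquad a\mapsto a,\quad b\mapsto b,\quad c\mapsto\tau_J^{-1}.$$
The relations are preserved because $a$ commutes with $bab$ and $c$, and $b$ commutes with $(\tau_J^{-1}b)^{-2}=aba\,cbc$. The inverse is given by $c\mapsto(cbab)^{-1}$. By (D3), it follows that $C_{A_J}(\tau_J)\cong C_{A_J}(c)\cong\mathbb Z\times F_2$.

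**Proposition 3.3.** *Suppose $x\ne1$ and $C(x)$ contains $F_2$. After conjugating $x$, one of the following holds.*

* **(R)** *$x$ is a power of a generator.*
* **(D)** *$x\in\langle z_{ab}\rangle$ and $C(x)=A_{ab}$, for an edge with $m_{ab}\ge3$.*
* **(P)** *$x\in A_K$ and $C(x)=C_{A_K}(x)\times A_L\cong\mathbb Z\times A_L$, for a product pair $(K,L)$.*
* **(E)** *$x$ has nonzero height and $C(x)\le A_J$ for a Euclidean triangle $J$. Moreover, either the class of $x$ lies in $2H_1(A)$, or $J$ has labels $(2,4,4)$ and $x$ is a power of $\tau_J$.*

*The element $x$ is elliptic in the first two cases and hyperbolic in the last two.*

*Proof.* If $x$ is elliptic, (D2) and (A3) give (R) or (D). Assume $x$ is hyperbolic.

*Step 1: a branching axis.* We have $\operatorname{Min}(x)=Y\times\mathbb R$, and $C(x)$ preserves this splitting and acts on $\mathbb R$ by translations [BH, II.6.8]. Since $\dim X=2$, the space $Y$ is an $\mathbb R$-tree. The pointwise stabiliser of a line in $X$ is cyclic, so the stabiliser in $C(x)$ of a point of $Y$ is solvable.

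A finitely generated group acting on an $\mathbb R$-tree with at most two ends preserves a point or a line. As $F_2$ is not solvable, $Y$ has at least three ends. So some axis $\ell$ bounds three flat half-planes in $\operatorname{Min}(x)$, any two of which form a flat. Let $E$ be one of these flats.

The line $\ell$ lies in the 1-skeleton. It contains no edge joining ranks 0 and 2, since such an edge lies in only two triangles. By (T), the tiles of $E$ are either all squares or all triangles of one type $J$.

*Step 2: squares.* Here $\ell$ is parallel to sides of the squares, so $x$ translates a row of squares. The sides along one boundary of the row have a constant type $k$, and the sides crossing the row have types in $\{k\}^\perp$. So $x$ is conjugate into the free group $A_{\{k\}^\perp}$.

Its support $K_0$ has at least two elements, because $x$ is hyperbolic. By Lemma 3.1, $L=K_0^\perp$ has at least two elements, and (P) holds with $K=L^\perp$.

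*Step 3: the centraliser in the triangle case.* Now $E$ carries the reflection tiling of type $J$, and the centres of its tiles lie in one coset $gA_J$. The perpendiculars from the centre of a triangle to two of its sides are not collinear, so $\ell$ is a wall.

Let $y\in C(x)$. The flats $E$ and $yE$ correspond to lines in $Y$, and some line in $Y$ shares a ray with each of them. The flat over that line shares whole tiles with both $E$ and $yE$. So all three flats have type $J$ and centres in $gA_J$. Thus $yg\in gA_J$, and $C(x)\le gA_Jg^{-1}$.

*Step 4: the jumps.* Take $\ell$ horizontal. The height of the centre of a tile is an admissible function on $E$, with nonzero, $x$-invariant jumps.

Consider a vertex of label $m\ge3$ on a horizontal wall. Let $j_0$ be the upward jump across that wall, and let $j_1,\dots,j_{m-1}$ be the jumps met on passing above the vertex from left to right. By (A4) there are an index $i$ and a sign $\delta=\pm1$ with
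$$j_p=\delta\quad(p<i),\qquad j_p=-\delta\quad(p>i).\tag{1}$$
Call the vertex *coherent* if $j_1=\dots=j_{m-1}=\pm1$.

First suppose the vertex is on $\ell$. Replacing the lower half-plane by the third half-plane changes $j_0$ and leaves $j_1,\dots,j_{m-1}$ unchanged. So we have two instances of (1), with indices $i$ and $i'$. If either index is 0, the vertex is coherent. Otherwise the two signs are opposite. Comparing the values of $j_1$ shows that one index is 1, and comparing the values of $j_{m-1}$ shows that the other is $m-1$. Again the vertex is coherent.

It follows that $j\circ\rho_\ell=j$, and that $j=\pm1$ on all oblique walls. By Lemma 3.2, we have $j_1=j_{m-1}=\pm1$ at every vertex of label at least 3 on every horizontal wall. By (1), all these vertices are coherent.

The vertices of maximal label form a lattice. Each lies on a horizontal wall, every wall contains one, and the lattice is generated by steps along non-horizontal walls. Hence $j$ is constant. Reversing left and right if necessary, $j=1$.

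*Step 5: reading off $x$.* For a suitable tile with centre $g$, the element $g^{-1}xg$ is now a nonzero power of the positive word read just above $\ell$ over one period of the types. Up to renaming, the possibilities are as follows.

| $(m_{ab},m_{bc},m_{ac})$ | labels along $\ell$ | word |
|---|---|---|
| $(3,3,3)$ | $3,3,3$ | $ba\,cb\,ac$ |
| $(4,4,2)$ | $4,4$ | $aba\,cbc$ |
| $(4,4,2)$ | $4,2$ | $bab\,c$ |
| $(6,3,2)$ | $6,2$ | $babab\,c$ |
| $(6,3,2)$ | $6,3,2,3$ | $ababa\,cb\,a\,bc$ |

The third word is $\tau_J$. The others have class in $2H_1(A)$; in the fourth row we use that $b$ and $c$ are conjugate. This gives (E). ∎

**Corollary 3.4.** *The family of conjugates of the subgroups $A_K$, where $(K,L)$ is a product pair, does not depend on the Artin generating set.*

*Proof.* We claim that it is the family of subgroups $C([C(x),C(x)])$, where $1\ne x\in[A,A]$ and $C(x)$ contains $F_2$. Such an $x$ has height zero, so it satisfies (P). Lemma 3.1(3) then identifies the subgroup with a conjugate of $A_K$. Conversely, $A_K$ arises from any $x\in[A_K,A_K]$ with support $K$. ∎

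## 4. Matching the reflections

Write $R=R_S$ and $R'=R_{S'}$. Conjugating or inverting $S'$ does not change $R'$.

**Lemma 4.1.** *Let $s\in S\setminus R'$, and suppose $s$ is not an even tip. Then one of the following holds.*

* **(a)** *After conjugating $S'$, there are product pairs $(K,L)$ in $S$ and $(K',L')$ in $S'$ with $A_L=A_{L'}$. Moreover, $s\in K$ and $s$ has no neighbours outside $L$.*
* **(b)** *$s$ is conjugate to $\tau_{J'}^{\pm1}$ for a $(2,4,4)$-triangle $J'\subseteq S'$, and $s$ has valence at most two.*

*Proof.* Apply Proposition 3.3 to $s$, with respect to $S'$. The class of $s$ in $H_1(A)$ is primitive, so (R) would give $s\in R'$. Case (D) is excluded by (A3) and (D3). In case (E), primitivity shows that $s$ is conjugate to $\tau_{J'}^{\pm1}$. Then $C(s)\cong\mathbb Z\times F_2$, which gives (b).

In case (P), use Corollary 3.4 to conjugate $S'$ so that $A_{K'}=A_K$ for a product pair $(K,L)$ in $S$. Taking centralisers gives $A_{L'}=A_L$. Some conjugate $x\in A_K$ of $s$ satisfies $C(x)=C_{A_K}(x)\times A_L$.

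This $x$ is elliptic on $X$ and has height one. By Lemma 3.1 it is conjugate in $A_K$ to some $k\in K$, so $C(k)=\langle k\rangle\times A_L$. For every neighbour $t$ of $k$ we have $z_{kt}\in C(k)$, so $t\in L$ by (A1). All edges at $k$ are therefore labelled 2, and $s=k$ by (A2). ∎

We need two facts about actions of $A$ on simplicial trees without inversions.

**(i)** If $u$ is hyperbolic, then $C(u)$ translates its axis. So the axis is fixed pointwise by $[C(u),C(u)]$ and by every elliptic element of $C(u)$.

**(ii)** Adjacent generators $u,b$ that are both elliptic have a common fixed point. Otherwise $ub$, and hence $z_{ub}$, would be hyperbolic, and both generators would fix its axis by (i).

**Lemma 4.2 (exchange).** *Let $L\subseteq S$ and $L'\subseteq S'$ generate the same subgroup $H$. Assume one of the following.*

* **(a)** *$L$ and $L'$ belong to product pairs.*
* **(b)** *$L=\{a\}$ and $L'=\{a'\}$, and no other vertex in the odd class of $a$ or of $a'$ is a cut vertex.*

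*Let $Q$ be the set of vertices of $L^\perp$ with no neighbours outside $L$, and define $Q'$ similarly. Then some automorphism of $A$ maps $Q$ onto $Q'$ and maps every other element of $S$ to a conjugate of itself.*

*Proof.* Let $V_1,\dots,V_n$ be the vertex sets of the components of $\Gamma\setminus(L\cup Q)$, and put $B_i=A_{L\cup V_i}$. Then
$$A=B_1*_H\cdots*_HB_n*_H(H\times A_Q).$$
View this as a graph of groups with a central vertex group $H$, one edge to each $B_i$, and one loop for each $q\in Q$. All edge groups are $H$. Let $\mathcal T$ be the Bass–Serre tree.

Put $N=C(H)$, $Z=N\cap H$ and $N_i=N\cap B_i$. We claim that
$$N/Z=(N_1/Z)*\cdots*(N_n/Z)*A_Q.\tag{2}$$
In case (a) this is immediate, since $Z=1$, $N=A_{L^\perp}$ and $N_i=A_{L^\perp\cap V_i}$. In case (b), suppose a reduced product $g_1\cdots g_p$ in the amalgam commutes with $a$. Then $g_pag_p^{-1}\in H$, so $g_pag_p^{-1}=a$ by height. By induction every $g_i$ commutes with $a$, which gives (2).

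The $N$-translates of the star of the central vertex form a subtree $\mathcal T_0$, all of whose edges have stabiliser $H$. A subgroup of $N$ that is elliptic on $\mathcal T$ fixes a vertex of $\mathcal T_0$. So it lies in $Z$ or is $N$-conjugate into some $N_i$.

Define $\mathcal T'$, $\mathcal T_0'$ and $N_j'$ in the same way from $S'$.

*Claim: each $N_i$ is elliptic on $\mathcal T'$.*

*Case (a).* We may assume $L^\perp\cap V_i\neq\emptyset$. Then $|V_i|\ge2$, by the definition of $Q$. Let $u\in V_i$ have valence at least two in $\Gamma$, and choose distinct neighbours $b,c$ with $b\in V_i$.

By (D3), the commutator $[z_{ub},z_{uc}]$ has an axis in $T_u$ passing through vertices of type $\{u,b\}$. This type is disjoint from $L$. By Lemma 3.1(1), the commutator is not conjugate into $H$. So $u$ is elliptic on $\mathcal T'$, by (i).

Now let $p,p'\in L^\perp\cap V_i$. Both are elliptic, and their fixed trees meet the $N$-invariant tree $\mathcal T_0'$. If the fixed trees were disjoint, they would be separated by an edge of $\mathcal T_0'$. Join $p$ to $p'$ by a simple path in $V_i$. All its vertices are elliptic, and the union of their fixed trees is connected by (ii). So one of these vertices fixes the separating edge, and therefore lies in $H=A_L$. This contradicts (A1). By Helly's property for trees, $N_i$ is elliptic.

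*Case (b).* We show that $B_i$ is elliptic. Edge stabilisers are cyclic, so by (i) every element whose centraliser contains $F_2$ is elliptic. This covers the generators of valence at least two.

Let $u\in V_i$ have a single neighbour $b$. If $m_{ub}\ge3$, then $z_{ub}$ is elliptic and fixes no edge. If $m_{ub}=2$, then $b\neq a$ and $b$ is a cut vertex, so $b$ is not conjugate to $a$. Then $b$ is elliptic and fixes no edge. In both cases $u$ is elliptic by (i).

Suppose the fixed trees of $u_1,u_2\in V_i\cup\{a\}$ are separated by an edge. The stabiliser of this edge contains at most one element $u$ of $S$, and $u$ is conjugate to $a$. Every simple path in $\Gamma$ from $u_1$ to $u_2$ stays in $V_i\cup\{a\}$, so by (ii) it contains $u$ as an interior vertex. Thus $u$ is a cut vertex, and so $u=a$. This contradicts the connectedness of $V_i$. Helly's property finishes the proof of the claim.

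The claim also holds with $S$ and $S'$ interchanged. So each nontrivial $N_i/Z$ is conjugate into some $N'_j/Z$, and conversely. In a free product, distinct conjugates of the factors intersect trivially. Hence the nontrivial factors correspond bijectively, and $c_iN_ic_i^{-1}=N'_{j(i)}$ for some $c_i\in N$. Killing these factors in (2) gives $|Q|=|Q'|$. Put $c_i=1$ when $N_i=Z$.

Define an endomorphism $\alpha$ of $A$ to be the identity on $H$, conjugation by $c_i$ on $B_i$, and any bijection $Q\to Q'$ on $Q$. By (2) and its analogue for $S'$, it restricts to an automorphism $\alpha_0$ of $N$.

Define $\beta$ to be the identity on $H$, conjugation by $\alpha_0^{-1}(c_i)^{-1}$ on $B_i$, and $\alpha_0^{-1}$ on $Q$. Then $\alpha\beta=\mathrm{id}$. Since $\beta(N)\subseteq N$, it follows that $\beta|_N=\alpha_0^{-1}$. This gives $\beta\alpha=\mathrm{id}$ on the generators, so $\alpha$ is an automorphism. ∎

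**Proposition 4.3.** *After twisting $S$ and $S'$, and replacing $S$ by its image under an automorphism, we have $R=R'$.*

*Proof.* By Lemma 2.1 we may assume that each odd class of either graph contains at most one cut vertex. Choose $S$ in its $\operatorname{Aut}(A)$-orbit to maximise $|S\cap R'|$. Suppose $s\in S\setminus R'$.

*Case 1: $s$ is not an even tip.* If Lemma 4.1(a) holds, then Lemma 4.2(a) contradicts maximality. So $\tau_{J'}=b'a'b'c'$ lies in $R$ for some $(2,4,4)$-triangle $J'\subseteq S'$.

Its height with respect to $S$ is odd. So one of $a',c'$ has even height and is not in $R$. This vertex lies on a triangle and on an edge labelled 4. Lemma 4.1, with $S$ and $S'$ interchanged, therefore puts it in case (b). Hence $\tau_J\in R'$ for some $(2,4,4)$-triangle $J=\{a,b,c\}\subseteq S$.

Repeating this argument for $J$ shows that one of $a,c$, say $c$, is not in $R'$ and has valence two. Then $\eta$ extends by the identity to an automorphism of $A$. It replaces $c$ by $\tau_J^{-1}\in R'$, contradicting maximality.

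*Case 2: $s$ is an even tip, with neighbour $a$.* By Case 1, $a\in R'$.

Suppose $m_{as}=2$. The vertex $a$ is the only cut vertex in its odd class. Conjugate $S'$ so that $\langle a\rangle=\langle a'\rangle$, where $a'\in S'$ is chosen to be the cut vertex of its odd class if there is one. Lemma 4.2(b) now contradicts maximality.

Suppose $m_{as}\ge4$, and put $D=A_{as}=C(z_{as})$. With respect to $S'$, the element $z_{as}$ satisfies (D) or (E), since $D$ is not $\mathbb Z\times(\text{free})$.

In case (E) we may assume $D\le A_{J'}$ for a triangle $J'\subseteq S'$. By (i), (ii) and Helly's property, $A_{J'}$ fixes a vertex of the Bass–Serre tree of $D*_{\langle a\rangle}A_{S\setminus\{s\}}$. The only vertex fixed by $D$ has stabiliser $D$, so $A_{J'}=D$. This contradicts the first statement of Lemma 2.2.

So we may assume $D=A_{a's'}$ for an edge of $\Gamma'$, which has the same label as $as$. By (D2), after conjugating and inverting $S'$ we may assume $a'=a$. The automorphism $a\mapsto a$, $s\mapsto s'$ of $D$ extends by the identity to $A$, contradicting maximality.

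Thus $S\subseteq R'$. Since $S$ generates $H_1(A)$, every odd class of $\Gamma'$ contains a conjugate of an element of $S\cup S^{-1}$. Hence $R=R'$. ∎

## 5. Polygons of standard trees

From now on assume $R=R'$. Let $X'$ be the Deligne complex of $S'$.

**Lemma 5.1.** *The stabilisers of rank 2 vertices are the same for $X$ and $X'$.*

*Proof.* By symmetry, it suffices to show that $A_{st}$ is the stabiliser of a rank 2 vertex of $X$ for each edge $st$ of $\Gamma'$.

Suppose $m_{st}\ge3$. The group $A_{st}=C(z_{st})$ is generated by elements that are elliptic on $X$. If $z_{st}$ were hyperbolic, this group would act trivially on the $\mathbb R$-factor of $\operatorname{Min}(z_{st})$, although it contains $z_{st}$. So $z_{st}$ is elliptic. By (A3) and (D3), it satisfies (D) in Proposition 3.3.

Suppose $m_{st}=2$. The commuting reflections $s,t$ fix a common rank 2 vertex $v$ of $X$. If $v$ has label 2, they generate its stabiliser, by (D2). Otherwise let $z$ generate the centre of that stabiliser. By (A3), $\langle s,z\rangle=\langle t,z\rangle$, so $t=s^{\pm1}z^k$. The height of $z$ has absolute value at least 4, so $k=0$, which is absurd. ∎

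Let $\Theta$ be the bipartite graph whose vertices are the subgroups $\langle r\rangle$ for $r\in R$ and the rank 2 stabilisers, with edges given by inclusion. It is the incidence graph of standard trees and rank 2 vertices in both $X$ and $X'$. It contains subdivided copies of $\Gamma$ and $\Gamma'$.

For an edge $e$ of $\Gamma'$, let $v_e$ be the vertex of $X$ with stabiliser $A_e$, and let $\phi(e)$ be its type. The edges of either graph correspond to the conjugacy classes of rank 2 stabilisers. So $\phi$ is a label-preserving bijection from the edges of $\Gamma'$ to those of $\Gamma$.

The natural map $X^*\to\Theta$ replaces each standard tree by the cone on its rank 2 vertices, so it is a homotopy equivalence. The contractible complex $X$ is obtained from $X^*$ by coning off the graphs $g\Gamma$. Therefore
$$H_1(\Theta;\mathbb F_2)=\bigoplus_{g\in A}H_1(g\Gamma;\mathbb F_2),\tag{3}$$
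and likewise for $\Gamma'$.

Give weight $\frac12(\pi-\pi/m)$ to each edge of $\Theta$ at a vertex of label $m$. This extends the weights on both $\Gamma$ and $\Gamma'$. Write $w(c)$ for the weight of a path $c$.

A closed path in $\Gamma$, $\Gamma'$ or $\Theta$ is *indecomposable* if its class in the mod 2 homology of that graph is not a sum of classes of strictly lighter closed paths. Such a path is an embedded cycle. The possible weights form a discrete set, so every closed path is homologous to a sum of indecomposable cycles of no greater weight.

An edge of $\Gamma$ or $\Gamma'$ has weight less than $\pi$, while any two edges have total weight at least $\pi$. A chord would therefore split a cycle into two lighter ones. So indecomposable cycles of $\Gamma$ and $\Gamma'$ are induced.

For the same reason, non-consecutive standard trees in an indecomposable cycle $c$ of $\Theta$ are disjoint. Joining the consecutive rank 2 vertices of $c$ by geodesics thus gives an embedded *polygon* $P_c\subseteq X^*$, with one side in each standard tree of $c$. By van Kampen's lemma it bounds a reduced diagram $M_c\to X$, which is a disc (see [MW]).

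**Lemma 5.2.** *Let $c$ be an indecomposable cycle of $\Theta$. Then $M_c$ has a tile $f_0$ whose type is an induced cycle of weight $w(c)$, and:*

1. *a corner of $P_c$ with label $m$ has angle $\pi/m$ in $M_c$;*
2. *all other boundary vertices have angle $\pi$;*
3. *all interior vertices other than the centre of $f_0$ have angle $2\pi$.*

*Moreover, a cycle of $\Gamma$ or $\Gamma'$ is indecomposable in that graph if and only if it is indecomposable in $\Theta$.*

*Proof.* Interior angles are at least $2\pi$, since the diagram is reduced and $X$ is CAT(0). Angles along the sides are at least $\pi$, since the sides are geodesics. The angle at a corner of label $m$ is a positive multiple of $\pi/m$. The Gauss–Bonnet formula
$$\sum_{v\text{ interior}}(2\pi-\angle v)+\sum_{v\text{ boundary}}(\pi-\angle v)=2\pi$$
therefore gives
$$\sum_{\text{tiles }f}\bigl(w(\partial f)-2\pi\bigr)\le w(c)-2\pi.\tag{4}$$
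All terms on the left are nonnegative, so $w(\partial f)\le w(c)$ for every tile $f$.

We have $[c]=\sum_f[\partial f]$ in $H_1(\Theta;\mathbb F_2)$. Since $c$ is indecomposable, some $\partial f_0$ is indecomposable of weight $w(c)$. Its type is then an induced cycle. Equality holds in (4), and hence in every estimate used. This proves (1)–(3).

We have also shown that every closed path in $\Theta$ is homologous to a sum of closed paths of no greater weight, each lying in some $g\Gamma$. So if a cycle of $\Gamma$ decomposes in $\Theta$, projecting to the summand $H_1(\Gamma;\mathbb F_2)$ of (3) decomposes it in $\Gamma$. The converse is clear. The same argument in $X'$ treats $\Gamma'$. ∎

The next proposition takes the place of the lemma on triangles of standard trees in [V2].

**Proposition 5.3.** *Let $c$ be an indecomposable cycle of $\Gamma'$. Every tile of $M_c$ other than $f_0$ is a square. In particular, every rank 2 vertex in the interior of a side of $P_c$ has label 2.*

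*Proof.* Such a vertex lies in at least two distinct tiles, so the second statement follows from the first.

Suppose some tile other than $f_0$ is not a square. By Lemma 5.2 it is a Euclidean triangle, of type $J$ say. By (T), every tile has type $J$. So $M_c$ is flat, and is isometric to a convex polygon in the reflection tiling of type $J$.

The corners of $M_c$ have distinct types, because $\phi$ is injective. Hence $M_c$ is a triangle with one corner of each type. It is similar to a tile but contains more than one tile.

Let $v$ be a vertex of label $m\ge3$ in the interior of a side, and let $T_r$ be the standard tree containing that side. As in [V2], translate the $m$ tiles at $v$ by $r^2$. Together with the original tiles, they give a relation as in (A4) in which the two jumps across the side are $\pm2$. So the $m-1$ jumps between consecutive tiles of $M_c$ at $v$ are all $1$ or all $-1$.

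Let $W$ be the group generated by the reflections of the plane in the sides of $M_c$. It has $M_c$ as a fundamental domain. Assign to each tile of $M_c$ the height of its centre, and extend $W$-invariantly to the plane. By (A4) and the previous paragraph, this function is admissible. The walls with zero jump are exactly the mirrors of $W$.

Take as horizontal the side $\ell$ of $M_c$ opposite a largest angle. The group $W$ contains $\rho_\ell$ and a nontrivial horizontal translation, so Lemma 3.2 applies.

The tile at the corner opposite $\ell$ is homothetic to $M_c$. For $(3,3,3)$ and $(2,4,4)$ this is clear. For $(2,3,6)$, the wall containing the side of the tile with ends labelled 2 and 6 carries no label 3, so it leads to the corner of $M_c$ labelled 6.

This tile therefore has a horizontal side, lying on a wall $\ell'$. An endpoint $p$ of that side is interior to an oblique side of $M_c$, which lies on a wall $M$. The only mirror of $W$ through $p$ is $M$. So $j(M)=0$, while $\ell'$ and $\rho_{\ell'}M$ have nonzero jumps. This contradicts Lemma 3.2. ∎

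## 6. Proof of Theorem A

By Lemma 2.2 and Proposition 4.3, we may work in the setting of Section 5.

Let $c$ be an indecomposable cycle of $\Gamma'$. The type of the edges of a standard tree does not change at a vertex of label 2. By Proposition 5.3, for each vertex $u$ of $c$, the side of $P_c$ in $T_u$ therefore has a constant type $\theta_c(u)\in S$. The subgroups $\langle u\rangle$ and $\langle\theta_c(u)\rangle$ are conjugate. By Lemma 5.2(1), $\theta_c$ maps the two ends of each edge $e$ of $c$ onto the two ends of $\phi(e)$.

Call an edge $e$ of $\Gamma'$ *good* if $\theta_c|_e$ is the same for all indecomposable cycles $c$ through $e$. Even edges are good, because the two generators of an even edge generate non-conjugate subgroups of the edge group.

**Step 1: after twisting $S'$, every edge is good.** Let $e=st$ be an odd edge that is not good. Fix a bijection $\theta$ from its ends to those of $\phi(e)$. If an edge $f\ne e$ meets $e$ at $u$, then the geodesic $[v_e,v_f]$ lies in $T_u$. Let $\Omega$ be the set of such $f$ for which the first edge of this geodesic does not have type $\theta(u)$.

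We check that every indecomposable cycle $c$ contains an even number of edges of $\Omega$.

* Suppose $c$ contains $e$. Its two edges adjacent to $e$ both lie in $\Omega$ if $\theta_c|_e\ne\theta$, and neither does otherwise.
* Suppose $c$ does not contain $e$. Being induced, it contains at most one end $u$ of $e$. If it does contain one, let $f,f'$ be its edges at $u$. By Proposition 5.3, the side $[v_f,v_{f'}]\subseteq T_u$ avoids $v_e$. So $[v_e,v_f]$ and $[v_e,v_{f'}]$ begin with the same edge.

Indecomposable cycles span $H_1(\Gamma';\mathbb F_2)$, so $\Omega$ is the coboundary of a function $\chi\colon S'\to\mathbb F_2$. We may take $\chi(s)=\chi(t)=0$. Let $\Gamma_i$ be the subgraph spanned by $\{s,t\}\cup\chi^{-1}(i)$. Every edge of $\Omega$ meets $e$, so $\Gamma'=\Gamma_0\cup\Gamma_1$ and $\Gamma_0\cap\Gamma_1=e$. Twist $S'$ by conjugating the vertices of $\Gamma_1$ by $\Delta=\Delta_{st}$.

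Both before and after the twist, every induced cycle lies in one of the two pieces. By Lemma 5.2, indecomposability can be tested in $\Theta$, where it is $A$-invariant. So the new indecomposable cycles are the old ones in $\Gamma_0$, together with the translates $\Delta c$ of the old ones in $\Gamma_1$. Since $A$ preserves types in $X$,
$$\theta_{\Delta c}(\Delta u\Delta^{-1})=\theta_c(u).$$

All indecomposable cycles through a given edge other than $e$ lie in the same piece, so good edges remain good. The indecomposable cycles through $e$ in $\Gamma_0$ induce $\theta$. Those in $\Gamma_1$ induce the other bijection, so their translates induce $\theta$, because $\Delta$ interchanges $s$ and $t$. Thus $e$ has become good. Repeating this finishes Step 1.

**Step 2: mapping the blocks.** An edge $e$ that lies on a cycle also lies on an indecomposable cycle. Let $\theta_e$ be the common value of $\theta_c|_e$.

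If $e$ lies on no cycle, choose a bijection $\theta_e$ from its ends to those of $\phi(e)$ such that $\langle u\rangle$ is conjugate to $\langle\theta_e(u)\rangle$ for both ends $u$. This is possible by (D2). For odd $e$ either bijection works, and for even $e$ the two ends generate non-conjugate subgroups of $A_e$.

Fix a block $B$ of $\Gamma'$, a vertex $u\in B$, and $y\in S$. Consider the set of edges $e$ of $B$ at $u$ with $\theta_e(u)=y$. It meets every indecomposable cycle evenly, and hence meets every cycle evenly. Any two edges of $B$ at $u$ lie on a common cycle. So $\theta_e(u)$ is the same for all edges $e$ of $B$ at $u$. We obtain a graph map $\theta_B\colon B\to\Gamma$ that induces $\phi$ on edges.

**Step 3: conclusion.** The bijection $\phi$ sends each indecomposable cycle to a closed path. So it sends the mod 2 cycle space of $\Gamma'$ into that of $\Gamma$. By symmetry, it induces an isomorphism of cycle spaces. It therefore preserves the edge sets of cycles, the edge sets of blocks, and the first Betti number of each block.

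So $\theta_B$ maps $B$ onto a block of $\Gamma$ with the same number of edges and the same Betti number, and hence with the same number of vertices. Thus $\theta_B$ is an isomorphism of labelled graphs onto that block, and these maps match the blocks of $\Gamma'$ bijectively with those of $\Gamma$.

The odd classes of both graphs correspond to the conjugacy classes of subgroups $\langle r\rangle$ with $r\in R$, and each $\theta_B$ respects this correspondence. Apply Lemma 2.1 to both graphs, with corresponding choices of the vertices $o(B,O)$. The two resulting labelled graphs are isomorphic. Hence $\Gamma$ and $\Gamma'$ are twist equivalent. ∎

## 7. Proof of Theorem B

Let $S'$ be the image of $S$ under an automorphism. There are no labels 2 and no vertices of valence one. So Lemma 4.1, applied in both directions, gives $R=R'$. By Proposition 5.3, the diagram $M_c$ is a single tile for each indecomposable cycle $c$ of $\Gamma'$. Let $g_c$ be its centre.

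Fix an edge $e$ of $\Gamma'$ and an indecomposable cycle $c_0$ through it. Let $\Omega$ be the set of edges $f$ adjacent to $e$ such that the first edge of $[v_e,v_f]$ is not in $P_{c_0}$.

Let $c$ be an indecomposable cycle through $e$, and write $\phi(e)=ab$. Suppose $P_c$ and $P_{c_0}$ share an edge at $v_e$, of type $a$ say. Then $g_c=g_{c_0}a^k$ for some $k$. Their other edges at $v_e$ have type $b$ and lie in the same standard tree. So $a^k$ commutes with $b$, and $k=0$ by (A3). Thus $c$ contains no edge of $\Omega$ if $g_c=g_{c_0}$, and contains two otherwise. Indecomposable cycles not containing $e$ meet $\Omega$ evenly, as in Step 1 of Section 6.

So $\Omega$ is the coboundary of a function $\chi$ vanishing on the ends of $e$. The remaining vertices span a connected graph, so $\chi$ is constant on them. The cycle $c_0$ shows that this constant is zero. Hence $\Omega=\emptyset$, and $g_c$ takes a single value $g_e$ on all indecomposable cycles through $e$.

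The graph $\Gamma'$ is a single block. So the argument of Step 2 of Section 6 shows that $g_e=g$ is independent of $e$. Therefore $g^{-1}S'g\subseteq S\cup S^{-1}$.

By (A4), for an edge $ab$, the elements $a$ and $b^{-1}$ do not satisfy the relation of that edge. Since the graph is connected, $g^{-1}S'g$ equals $S$ or $S^{-1}$. After composing with a conjugation and possibly the inversion, the automorphism permutes $S$. By (A1) and (A3), it is then a graph automorphism. ∎
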